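\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Aa}{\mathscr{A}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\Kk}{\mathscr{K}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vn}{\mathbin{\overline{\otimes}}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Not}[Def]{Notation}
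\newtheorem{Ex}[Def]{Example}
\newtheorem{Assumption}[Def]{Assumption}
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Th}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}

\title{Ergodic Actions of Noncompact Lie Groups\\ and Spectral Triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An ergodic action of a connected $n$-dimensional Lie group on a von Neumann algebra with an invariant state defines a Dirac operator. Gabriel and Grensing proved that this operator is $n^+$-summable if the group is compact. We show that, for an arbitrary group, compactness of the resolvent already forces $n^+$-summability, traciality of the state and injectivity of the algebra. For amenable groups, the resolvent is compact exactly when the action has a spectral gap. For semisimple groups with finite centre and no compact factors, it is compact exactly when the algebra is a flat bundle of matrix algebras over a compact quotient $G/\Gamma$. This classification rests on a theorem with no spectral hypothesis: every faithful action of a centre-free semisimple Lie group without compact factors on a $\mathrm{II}_1$ factor is strictly outer.
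\end{abstract}

\section{Introduction}

Whether a homogeneous space of finite volume is compact can be read off from the spectrum of its Laplacian. This criterion keeps its meaning when the space is replaced by an operator algebra with an ergodic action of a Lie group $G$, and so it singles out a class of compact noncommutative homogeneous spaces.

The differential geometry of such actions goes back to Connes \cite{Co80}. Rieffel \cite{Ri} combined their infinitesimal generators $\partial_j$ with Clifford matrices $F_j$ into the operator
\begin{equation}
\label{Eqn:Dirac}
D=\sum_{j=1}^n \partial_j\otimes F_j ,\qquad n=\dim G .
\end{equation}
Our starting point is the article \cite{GG} of Gabriel and Grensing, who proved that $D$ defines an $n^+$-summable real spectral triple when $G$ is \emph{compact} and the action is ergodic. They rely on the theorem of H\o egh-Krohn, Landstad and St\o rmer \cite{HLS}: in this situation the invariant state is a trace, the algebra is injective, and multiplicities are bounded by those of $L^2(G)$.

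For noncompact groups these tools are missing. The last section of \cite{GG} points out that summability sometimes survives, as for quantum Heisenberg manifolds, and sometimes does not. Two questions arise. Which actions of a noncompact Lie group give finitely summable spectral triples? And which noncommutative spaces appear in this way? For instance, does the unit tangent bundle of a closed hyperbolic surface have $\mathrm{PSL}_2(\R)$-homogeneous analogues comparable to the irrational noncommutative tori? We prove the following (see Theorems \ref{Thm:Sum} and \ref{Thm:Main}).

\begin{Th}
\label{Thm:Intro}
Let a connected Lie group $G$ of dimension $n$ act ergodically on a von Neumann algebra $M$, preserving a faithful normal state $\varphi$. Let $D$ be the operator \eqref{Eqn:Dirac} in the GNS representation of $\varphi$.
\begin{enumerate}
\item If $D$ has compact resolvent, then $D$ is $n^+$-summable, $\varphi$ is a trace, $M$ is injective, and every smooth vector is given by a smooth element of $M$.
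\item If $G$ is amenable, then $D$ has compact resolvent if and only if the action has a spectral gap.
\item If $G$ is semisimple with finite centre and no compact factors, and the action is faithful, then $D$ has compact resolvent if and only if
$$M\cong L^\infty(G,M_k(\C))^\Gamma$$
equivariantly, for a cocompact lattice $\Gamma\subset G$ and an irreducible projective representation $\Gamma\to PU(k)$.
\end{enumerate}
\end{Th}

Here and below, von Neumann algebras have separable predual. The theorem has two aspects.
\begin{itemize}
\item An ergodic action of a compact group has a spectral gap. Points 1 and 2 thus extend both the summability theorem of \cite{GG} and, for connected Lie groups, the finiteness theorem of \cite{HLS}.
\item Point 3 is a complete classification. For these groups, the only compact noncommutative homogeneous spaces are matrix bundles over the classical ones.
\end{itemize}

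The main difficulty in point 3 is to exclude $\mathrm{II}_1$ factors. We deduce this from a result on \emph{all} actions on such factors (see Theorem \ref{Thm:Outer}).

\begin{Th}
\label{Thm:Intro2}
Let $G$ be a connected semisimple Lie group with trivial centre and no compact factors. Every faithful continuous action of $G$ on a $\mathrm{II}_1$ factor $M$ is strictly outer, that is,
$$M'\cap(M\rtimes G)=\C 1 .$$
In particular $M\rtimes G$ is a factor.
\end{Th}

Let us compare these statements with earlier work. For quantum Heisenberg manifolds, Chakraborty and Sinha \cite{CS} obtained summability by an explicit computation. The continuation \cite{FG} of \cite{GG} concerns compact groups. The counterpart of point 3 for compact simple groups is a question going back to \cite{HLS}, which Wassermann \cite{Wa} answered for $SU(2)$. We do not address that question, and our proof uses noncompactness at several places. In the commutative setting, Adve \cite{Ad} characterises the spaces $L^2(\mathrm{PSL}_2(\R)/\Gamma)$ by discreteness of the spectrum. His hypotheses differ from ours, since he assumes commutativity but not boundedness of the multiplication.

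Strictly outer actions were studied systematically by Vaes \cite{Va05}. For nondiscrete groups, outerness of the individual automorphisms does not imply strict outerness. Marrakchi and Vaes \cite{MV} proved that it does when the factor is full; see also \cite{Mo}. Theorem \ref{Thm:Intro2} puts no restriction on the $\mathrm{II}_1$ factor. This matters here, because by point 1 the factor to be excluded is the hyperfinite one.

Several ideas below are borrowed. Traciality is obtained, as in \cite{HLS}, by opposing exponential to polynomial growth. We use Furstenberg's proof of the Borel density theorem \cite{Fu}, and Prop.~\ref{Prop:State} imitates the classical proof of relative property (T) for $\mathrm{SL}_2(\R)\ltimes\R^2$. The isotropy condition in Prop.~\ref{Prop:Dirac} is of the kind found by Drinfeld for Poisson homogeneous spaces \cite{Dr}. The last step of Theorem \ref{Thm:Outer} is in the spirit of Bieberbach's theorem.

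\bigbreak

Section \ref{Sec:Prelim} fixes the setting. Section \ref{Sec:Sum} shows that local averages of the action are dominated by the invariant state, and derives points 1 and 2. Section \ref{Sec:Crossed} constructs an invariant state on $M'\cap(M\rtimes G)$ for semisimple $G$. Section \ref{Sec:Outer} studies this algebra at small scales and proves Theorem \ref{Thm:Intro2}. The two lines of argument meet in Section \ref{Sec:Main}, which contains the classification. Examples are collected in Section \ref{Sec:Ex}.

\section{Spectral triples and invariant states}
\label{Sec:Prelim}

\begin{Assumption}
\label{Ass:1}
$G$ is a connected Lie group of dimension $n\geqslant1$ with Lie algebra $\g$. It acts on a von Neumann algebra $M$ by a continuous action $\alpha$, which preserves a faithful normal state $\varphi$.
\end{Assumption}

This includes the GNS setting of \cite{GG}: given a unital $C^*$-algebra with an invariant trace, one takes for $M$ its weak closure.

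\begin{Not}
Let $\Hh_0=L^2(M,\varphi)$, with cyclic vector $\Omega$, and put $U_gx\Omega=\alpha_g(x)\Omega$. We write $\Hh_0^\infty$ for the smooth vectors, $\Aa\subset M$ for the norm-smooth elements, and $A$ for the norm closure of $\Aa$. A finite measure $\mu$ on $G$ gives maps $\alpha_\mu=\int\alpha_g\,d\mu(g)$ and $U(\mu)=\int U_g\,d\mu(g)$. Its image under inversion is $\check\mu$. Integrable functions are identified with measures by means of a left Haar measure.

We fix a basis $(X_j)$ of $\g$, declare it orthonormal, and denote the corresponding generators by $\partial_j$. We put $G(r)=\exp\{|X|\leqslant r\}$ and let $f_r$ be the uniform probability density on $G(r)$. Thus $\|f_r\|_\infty\leqslant Cr^{-n}$ for $r\leqslant1$. Constants denoted $C$ may change from line to line.
\end{Not}

Let $F_j$ be skew-adjoint matrices on the spinor space $S$ with $F_jF_k+F_kF_j=-2\delta_{jk}$. Then \eqref{Eqn:Dirac} is symmetric on $\Hh_0^\infty\otimes S$ and has bounded commutators with $\Aa$. If $\varphi$ is a trace, it has a real structure and satisfies the first order condition \cite[Sections 2 and 3]{GG}.

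\begin{Def}
The action is \emph{ergodic} if $M^G=\C1$. It has a \emph{spectral gap} if $\Hh_0\ominus\C\Omega$ does not weakly contain the trivial representation. A selfadjoint operator $D$ is \emph{$n^+$-summable} if the $k$-th singular value of $(1+D^2)^{-1/2}$ is $O(k^{-1/n})$.
\end{Def}

The Laplacian $L=-\sum\partial_j^2$ is essentially selfadjoint on $\Hh_0^\infty$ \cite{Ne}. Let $N(\lambda)$ be the rank of its spectral projection for $[0,\lambda^2]$.

\begin{Prop}
\label{Prop:Basic}
The operator $D$ is essentially selfadjoint. Its closure has compact resolvent if and only if $L$ does, and then $U(f)$ is compact for all $f\in L^1(G)$. It is $n^+$-summable if $N(\lambda)=O(\lambda^n)$. Moreover,
\begin{equation}
\label{Eqn:Count}
N(\lambda)\leqslant4\,\|U(f_{1/(2\lambda)})\|_{HS}^2 .
\end{equation}
\end{Prop}

\begin{proof}
We have $D^2=L+B$, where $B=\sum_{j<k}[\partial_j,\partial_k]\otimes F_jF_k$ satisfies $\|B\xi\|^2\leqslant C\langle L\xi,\xi\rangle$. By the Kato--Rellich theorem, $D^2$ is essentially selfadjoint. Hence $D^2+1$, and therefore $D\pm i$, have dense range. The forms of $1+D^2$ and $1+L$ are equivalent, so the min-max principle compares their eigenvalues. For $f\in C_c^\infty(G)$ the operator $(1+L)U(f)$ is bounded, which gives the assertion on $U(f)$.

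Finally, $\|U_{\exp X}\xi-\xi\|\leqslant|X|\,\|L^{1/2}\xi\|$. So $U(f_{1/(2\lambda)})$ is bounded below by $1/2$ on the spectral subspace for $[0,\lambda^2]$, and \eqref{Eqn:Count} follows.
\end{proof}

From now on $D$ denotes the closure.

\section{Compact resolvent and summability}
\label{Sec:Sum}

We apply $\alpha$ and $\varphi$ entrywise to matrices over $M$, so that $\varphi$ maps $M_d(M)$ to $M_d(\C)$. The first step is an inequality of Ehrling type which is uniform in $d$.

\begin{Lem}
\label{Lem:Ehrling}
Let $w$ be a probability density on $G$ and let $\delta>0$. Suppose that there is a finite rank projection $\Pi$ on $\Hh_0$ such that $\|(1-\Pi)\xi\|\leqslant\delta$ for every unit vector $\xi\in\Hh_0\otimes\ell^2$ satisfying
\begin{equation}
\label{Eqn:Equi}
\|U_g\xi-\xi\|^2\leqslant\|w(g^{-1}\,\cdot\,)-w\|_1\qquad(g\in G).
\end{equation}
Then there is a constant $C$ such that, for all $d$ and all positive $y\in M_d(M)$,
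$$\|\alpha_{\check w}(y)\|\leqslant8\delta^2\|y\|+C\|\varphi(y)\| .$$
\end{Lem}

\begin{proof}
The standard form of $M_d(M)$ is $\Hh_0\otimes M_d(\C)$, with the Hilbert--Schmidt norm on the second factor, and $U\otimes1$ is the canonical implementation of $\alpha$. Let $\rho$ be a normal state on $M_d(M)$, and let $\xi$ be the vector of the positive cone representing $\rho\circ\alpha_{\check w}$. The Powers--St\o rmer inequality gives \eqref{Eqn:Equi}.

Take an orthonormal basis $\xi_1,\dots,\xi_l$ of $\Pi\Hh_0$, and $x_j'\in M'$ with $\|\xi_j-x_j'\Omega\|\leqslant\delta/l$. Then $\xi$ lies within $2\delta$ of a vector $\sum x_j'\Omega\otimes a_j$ with $\|a_j\|_{HS}\leqslant1$. Since $x'_j$ commutes with $y$,
$$\rho(\alpha_{\check w}(y))^{1/2}=\|y^{1/2}\xi\|\leqslant2\delta\|y\|^{1/2}+\sum_j\|x_j'\|\,\|\varphi(y)\|^{1/2}.$$
Now square and take the supremum over $\rho$.
\end{proof}

The next statement replaces the multiplicity bound of \cite{HLS}.

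\begin{Prop}
\label{Prop:Dom}
Assume that $D$ has compact resolvent, or that $G$ is amenable and the action has a spectral gap. For every compact $K\subset G$ there is a constant $C$ such that
\begin{equation}
\label{Eqn:Dom}
\alpha_f(x)\leqslant C\,\|f\|_\infty\,\varphi(x)
\end{equation}
for all bounded $f\geqslant0$ supported in $K$, all $d$ and all positive $x\in M_d(M)$.
\end{Prop}

\begin{proof}
It suffices to treat one probability density $f\in C_c(G)$ which is strictly positive on $K$. Put $y=\alpha_f(x)$, so that $\varphi(y)=\varphi(x)$. It is enough to prove
\begin{equation}
\label{Eqn:DomNorm}
\|y\|\leqslant C\|\varphi(x)\| .
\end{equation}
Indeed, \eqref{Eqn:Dom} then follows by applying this to $b^{-1/2}xb^{-1/2}$, with $b=\varphi(x)+\eps$, and letting $\eps\to0$.

Fix a continuous, strictly positive probability density $w_0$. The function $(g,h)\mapsto(w_0*\delta_g*f)(h)$ is continuous and strictly positive. For each compact $K'$ there is therefore $c>0$, independent of $d$ and $x$, with
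\begin{equation}
\label{Eqn:Return}
\alpha_{w_0}(\alpha_g(y))\geqslant c\,y\qquad(g\in K').
\end{equation}

Suppose that $D$ has compact resolvent. Then the hypothesis of Lemma \ref{Lem:Ehrling} holds for every $w$ and $\delta$: condition \eqref{Eqn:Equi} gives $\|U(f_r)\xi-\xi\|\leqslant\delta/2$ for a fixed small $r$, and $U(f_r)$ is compact. Take $K'=\{e\}$, $w=\check w_0$ and $8\delta^2=c/2$. We obtain $c\|y\|\leqslant\frac c2\|y\|+C\|\varphi(x)\|$, which is \eqref{Eqn:DomNorm}.

Suppose now that $G$ is amenable and that there is a spectral gap. The gap persists on $(\Hh_0\ominus\C\Omega)\otimes\ell^2$. By Reiter's condition \cite[Appendix G]{BHV}, some $w$ satisfies the hypothesis of Lemma \ref{Lem:Ehrling} with $\delta=1/4$ and $\Pi$ the projection onto $\C\Omega$. With $\mu=w*\check w$, iteration gives
$$\|\alpha_\mu^k(y)\|\leqslant2^{-k}\|y\|+2C\|\varphi(x)\| .$$
In the regular representation, $\lambda(\mu)$ is a positive operator. By amenability there is a unit vector $\eta\in C_c(G)$ with $\langle\lambda(\mu)\eta,\eta\rangle\geqslant3/4$, and hence $\langle\lambda(\mu)^k\eta,\eta\rangle\geqslant(3/4)^k$. Thus $\mu^{*k}(K')\geqslant(3/4)^k$ for $K'=\supp\eta\,(\supp\eta)^{-1}$. By \eqref{Eqn:Return},
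$$c\,(3/4)^k\|y\|\leqslant\|\alpha_{w_0}\alpha_\mu^k(y)\|\leqslant2^{-k}\|y\|+2C\|\varphi(x)\| .$$
A sufficiently large $k$ gives \eqref{Eqn:DomNorm}.
\end{proof}

\begin{Th}
\label{Thm:Sum}
Under Assumption \ref{Ass:1}, suppose that $D$ has compact resolvent, or that $G$ is amenable and the action has a spectral gap. Then:
\begin{enumerate}
\item $D$ is $n^+$-summable, $M$ is injective and $\Hh_0^\infty=\Aa\Omega$;
\item if the action is ergodic, it has a spectral gap and $\varphi$ is a trace.
\end{enumerate}
\end{Th}

\begin{Rem}
In the ergodic case, $(A,\Hh_0\otimes S,D)$ is thus an $n^+$-summable real spectral triple satisfying the first order condition. Its smooth vectors form a free $\Aa$-module of finite rank, as required by the finiteness axiom of \cite{Co96}.
\end{Rem}

\begin{proof}
We start with point 1. For a bounded probability density $f$ supported in $G(1)$, define a functional on the algebraic tensor product $M\odot M'$ by
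$$\rho_f(x\otimes x')=\langle\alpha_f(x)x'\Omega,\Omega\rangle .$$
Let $t=\sum x_i\otimes x_i'$. Applying \eqref{Eqn:Dom} to the matrix $(x_i^*x_j)$ and evaluating at the vector $(x_j'\Omega)$, we get
\begin{equation}
\label{Eqn:Coarse}
|\rho_f(t)|^2\leqslant\rho_f(t^*t)\leqslant C\|f\|_\infty\,\|t(\Omega\otimes\Omega)\|^2 .
\end{equation}
Let $J$ and $\Delta$ be the modular conjugation and the modular operator of $\varphi$. The vectors $\eta=Jx'\Omega$ form a core for $\Delta^{1/2}$, and $\rho_f(x\otimes x')=\langle U(f)x\Omega,\Delta^{1/2}\eta\rangle$. So \eqref{Eqn:Coarse} says that
\begin{equation}
\label{Eqn:HS}
\|\Delta^{1/2}U(f)\|_{HS}^2\leqslant C\|f\|_\infty .
\end{equation}
Conjugation by $J$ gives the same bound for $\Delta^{-1/2}U(f)$. It then holds for $U(f)$, because $\Delta+\Delta^{-1}\geqslant2$. By \eqref{Eqn:Count}, $N(\lambda)=O(\lambda^n)$.

By \eqref{Eqn:Coarse}, each $\rho_{f_r}$ extends to a state on $M\otimes_{\min}M'$. So does the limit $x\otimes x'\mapsto\langle xx'\Omega,\Omega\rangle$. Its GNS representation is the multiplication map, which is therefore continuous for the minimal norm. Hence $M$ is semidiscrete, and so injective \cite{EL}.

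For a probability density $f\in C_c(G)$ we have $\|\alpha_f(x)\|^2\leqslant\|\alpha_f(x^*x)\|\leqslant C_f\|x\Omega\|^2$. Thus $U(f)\Hh_0\subset M\Omega$ for every $f\in C_c(G)$. By the Dixmier--Malliavin theorem \cite{DM}, every smooth vector is a finite sum of vectors $U(f')U(f)\xi$ with $f,f'\in C_c^\infty(G)$. It therefore lies in $\Aa\Omega$.

\medbreak

We pass to point 2. Since $U(f_1)$ is compact, a sequence of almost invariant unit vectors has a subsequence converging to an invariant vector. This gives the spectral gap.

The group $\Delta^{it}$ commutes with $U$, so it preserves the finite-dimensional eigenspaces of $L$. If $\varphi$ is not a trace, $\Delta$ thus has an eigenvalue $\mu>1$. Averaging along the modular group and then smoothing along $G$, we find $0\neq x\in\Aa$ with $\Delta^{it}x\Delta^{-it}=\mu^{it}x$.

We claim that some finite sum $h=\sum_{i=1}^l\alpha_{g_i}(x^*x)$ is invertible. Otherwise there is a state $\rho$ of $M$ which vanishes on all $\alpha_g(x^*x)$. So does $\rho\circ\alpha_{f_1}$, and this state is normal by \eqref{Eqn:Dom}. That is impossible, because by ergodicity the supports of the $\alpha_g(x^*x)$ have supremum $1$.

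The elements $x_i=\alpha_{g_i}(x)h^{-1/2}$ are smooth eigenoperators with eigenvalue $\mu$, and $\sum x_i^*x_i=1$. Let $v_k$ be the column of all products $x_{i_1}\cdots x_{i_k}$. It is a product of $k$ amplifications of the isometry $v_1$, so $\|\alpha_{\exp X}(v_k)-v_k\|\leqslant Ck|X|$. For $r=1/(2Ck)$, the unit vector $v_k\Omega$ therefore satisfies $\|\Delta^{1/2}U(f_r)v_k\Omega\|\geqslant\mu^{k/2}/2$. By \eqref{Eqn:HS}, $\mu^k=O(k^n)$, a contradiction.
\end{proof}

\section{Crossed products by semisimple Lie groups}
\label{Sec:Crossed}

In this section and the next, neither ergodicity nor a compact resolvent is assumed.

\begin{Assumption}
\label{Ass:2}
$G$ is a connected semisimple Lie group with trivial centre and no compact factors. It acts faithfully and continuously on a $\mathrm{II}_1$ factor $M$ with trace $\tau$. Each basis vector $X_j$ lies in a simple ideal of $\g$.
\end{Assumption}

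The crossed product $M\rtimes G$ is generated by $M$ and unitaries $u_g$. We study
$$Z=M'\cap(M\rtimes G),$$
on which $G$ acts by $\beta_g=\Ad u_g$. The dual coaction is the normal homomorphism $\widehat\alpha\colon M\rtimes G\to(M\rtimes G)\vn L(G)$ with $\widehat\alpha(xu_g)=xu_g\otimes\lambda_g$. It restricts to $Z$. For $f$ in the Fourier algebra $A(G)=L(G)_*$, we put $T_f=(\id\otimes f)\widehat\alpha$. This normal map has norm at most $\|f\|_{A(G)}$, and $T_f(xu_g)=f(g)xu_g$.

The \emph{support} of $y\in M\rtimes G$ is the smallest closed subset of $G$ such that $T_fy=0$ for all $f\in C_c^\infty(G)$ supported outside it. We use the following standard facts \cite[Ch.~IV]{NT}. Only $0$ has empty support, and the elements supported in $\{e\}$ are those of $M$. We have $\supp T_fy\subset\supp f\cap\supp y$ and $\supp y^*=(\supp y)^{-1}$. For compact supports, $\supp yy'\subset\supp y\,\supp y'$, and $T_fy=y$ if $f=1$ near $\supp y$. Since $M$ is a factor, it follows that
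\begin{equation}
\label{Eqn:Scalar}
\begin{minipage}{0.85\textwidth}
\emph{a bounded sequence in $Z$ whose supports shrink to $\{e\}$ has only scalar weak cluster points.}
\end{minipage}
\end{equation}

\begin{Not}
For $\psi\in C_c^\infty(\g)$, possibly vector valued, and small $\eps>0$, define $\psi_\eps$ on $G$ by $\psi_\eps(\exp X)=\psi(X/\eps)$ for small $X$, and by $0$ elsewhere. We fix a smooth radial function $\chi\colon\g\to[0,1]$, equal to $1$ for $|X|\leqslant2$ and to $0$ for $|X|\geqslant3$. We also fix $t_i\in C_c^\infty(G)$ with $t_i(\exp X)=\langle X,X_i\rangle$ for small $X$, and put $|t|^2=\sum t_i^2$. The generators of $\beta$ are again denoted $\partial_i$. For $\beta$-smooth $z$, we let $\|z\|_{(l)}$ be the largest norm of a derivative $\partial_{i_1}\cdots\partial_{i_j}z$ with $0\leqslant j\leqslant l$. Finally, $\Uu$ is a free ultrafilter on $\mathbb N$.
\end{Not}

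A \emph{covariant pair} $(\pi,V)$ consists of a nondegenerate representation $\pi$ of $C_0(G)$, extended to bounded Borel functions, and a unitary representation $V$ of $G$, such that $V_g\pi(f)V_g^*=\pi(f(g^{-1}\cdot g))$.

\begin{Lem}
\label{Lem:Borel}
\begin{enumerate}
\item Let a group generated by unipotent one-parameter subgroups act on a finite-dimensional real vector space. Every invariant finite measure on a Grassmannian of this space is carried by the invariant subspaces.
\item Let $(\pi,V)$ be a covariant pair, and let $(\xi_k)$ be a bounded sequence of vectors with $\lim_\Uu\|V_g\xi_k-\xi_k\|=0$ for all $g$. Then $\lim_\Uu\|\pi(1_{G\setminus\{e\}})\xi_k\|=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Under a unipotent one-parameter group, the Pl\"ucker coordinates of a subspace are polynomials in time. So every orbit converges to a fixed point, and Poincar\'e recurrence gives point 1. This applies to all finite-dimensional representations of $G$, since $G$ has no compact factors.

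For point 2, map $G\setminus\{e\}$ to the projective space of $\End\g$ by $g\mapsto[\Ad g-1]$. The images of the spectral measures of the $\xi_k$ converge along $\Uu$ to a conjugation invariant measure on the closure of the range. By point 1, it suffices to show that no limit $[T]=\lim[\Ad g_k-1]$ has $T$ commuting with $\Ad G$. If $g_k\to g\neq e$, then $g$ would be central. If $g_k\to e$, then $T=\ad X$ and $X$ would be central. If $g_k\to\infty$, then $\|\Ad g_k\|\to\infty$, whence $[TX,TY]=0$ for all $X,Y$. The range of $T$ would then be a nonzero abelian ideal. All three cases are impossible.
\end{proof}

\begin{Lem}
\label{Lem:Scale}
There is an integer $m$ with the following property. For every compact $K\subset\g$ there is a constant $C$ such that, for all small $\eps$, all Banach spaces $E$ and all smooth $\Psi\colon\g\to E$ supported in $K$,
$$\|\Psi_\eps\|_{A(G)\pt E}\leqslant C\|\Psi\|_{C^m}.$$
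The same estimate holds in $A(G)\pt A(G)$ for scalar functions on $\g\times\g$.
\end{Lem}

\begin{proof}
Let $L_G$ be the left invariant Laplacian of the unimodular group $G$. Its heat kernel at $e$ is bounded by $C\max(s^{-n/2},1)$ at time $s$. Hence $(1+\eps^2L_G)^{-n}$ is the right convolution by a symmetric function of $L^2$-norm at most $C\eps^{-n/2}$. For scalar $\psi$, a computation in exponential coordinates gives $\|(1+\eps^2L_G)^n\psi_\eps\|_2\leqslant C\eps^{n/2}\|\psi\|_{C^{2n}}$. So $\psi_\eps$ is a convolution of two $L^2$-functions, and $\|\psi_\eps\|_{A(G)}\leqslant C\|\psi\|_{C^{2n}}$. In general, expand $\Psi$ in a Fourier series on a cube containing $K$ in its interior, multiply by a cutoff, and apply this bound to each term.
\end{proof}

We have $\beta_gT_{\psi_\eps}=T_{(\psi\circ\Ad g^{-1})_\eps}\beta_g$. Differentiating in $g$ and using Lemma \ref{Lem:Scale}, we get
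\begin{equation}
\label{Eqn:Smooth}
\|T_{\psi_\eps}z\|_{(l)}\leqslant C_{\psi,l}\,\|z\|_{(l)}\qquad\text{uniformly for small }\eps .
\end{equation}

\begin{Lem}
\label{Lem:Braid}
Let $z\in Z$ be smooth, and let $y\in Z$ be supported in $G(\eps)$, with $\eps$ small. Then
\begin{align*}
\|yz-zy\|&\leqslant C\eps\,\|y\|\,\|z\|_{(m+2)},\\
\Big\|yz-zy-\sum_i\partial_i(z)\,T_{t_i}(y)\Big\|&\leqslant C\eps^2\,\|y\|\,\|z\|_{(m+2)}.
\end{align*}
\end{Lem}

\begin{proof}
If $y=xu_g$ with $x\in M$, then $yz=\beta_g(z)y$. Suppose that $\chi_\eps(g)\beta_g(z)=\sum_jf_j(g)z_j$ with $\sum\|f_j\|_{A(G)}\|z_j\|<\infty$. By normality, $T_{\chi_\eps}(y)z=\sum_jz_jT_{f_j}(y)$ for all $y\in M\rtimes G$. Now write
$$\beta_{\exp\eps X}(z)=z+\eps\sum_i\langle X,X_i\rangle\,\partial_iz+R(X).$$
Here $\|\chi R\|_{C^m}\leqslant C\eps^2\|z\|_{(m+2)}$, so Lemma \ref{Lem:Scale} gives the second estimate. The same lemma gives $\|T_{t_i}y\|\leqslant C\eps\|y\|$, and hence the first.
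\end{proof}

Represent $M\rtimes G$ on $\Hh_0\otimes L^2(G)$ by $x\otimes1$ and $U_g\otimes\lambda_g$. The coefficients of the vectors $\Omega\otimes\eta$ show that each $\Phi\in A(G)\pt L^2(M)$ defines a normal functional
$$\omega_\Phi(xu_g)=\tau(x\,\Phi(g)),\qquad\|\omega_\Phi\|\leqslant\|\Phi\| .$$
The following lemma is the only step of Theorem \ref{Thm:Intro2} which uses the trace of $M$.

\begin{Lem}
\label{Lem:Negl}
If $\psi\in C_c^\infty(\g)$ is scalar valued and $\psi(0)=0$, then $\|\omega_{\psi_\eps}|_Z\|\to0$ as $\eps\to0$.
\end{Lem}

\begin{proof}
Let $G_1$ be a simple factor of $G$. Choose $H$ in its Lie algebra such that $\ad H$ is diagonalisable over $\R$ with largest eigenvalue $1$. Let $\mathfrak v$ be the corresponding eigenspace, which is an abelian subalgebra of nilpotent elements, and let $\ell\colon\g\to\mathfrak v$ be the spectral projection. With $a_s=\exp((\log s)H)$, we have $\eps\Ad(a_\eps^{-1})\to\ell$. We abbreviate $\theta_X=\alpha_{\exp\ell X}$.

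Call $\Psi\in C_c^\infty(\g,L^2(M))$ \emph{negligible} if $\|\omega_{\alpha_{a_\eps}\circ\Psi_\eps}|_Z\|\to0$. By Lemma \ref{Lem:Scale}, the negligible functions supported in a given compact set form a subspace which is closed for the $C^m$-norm. Let $\psi\in C_c^\infty(\g)$ be arbitrary for the moment.

\smallbreak

\emph{Step 1.} For $x\in\Aa$, $b\in M$ and $f\in C_c^\infty(G)$, the function $\Phi(g)=f(g)(\alpha_g(x)b-bx)$ satisfies $\omega_\Phi(y)=\omega_f(byx-bxy)$. So $\omega_\Phi$ vanishes on $Z$. We apply this to $\alpha_{a_\eps}(x)$, $\alpha_{a_\eps}(b)$ and $\psi_\eps$. Since $\alpha_{\exp\eps X}\alpha_{a_\eps}=\alpha_{a_\eps}\alpha_{\exp(\eps\Ad(a_\eps^{-1})X)}$, Lemma \ref{Lem:Scale} shows that
\begin{equation}
\label{Eqn:Negl}
X\longmapsto\psi(X)\big(\theta_X(x)b-bx\big)
\end{equation}
is negligible. Let $M_{\mathfrak v}$ be the set of elements $\int_{\mathfrak v}\eta(Y)\alpha_{\exp Y}(x_0)\,dY$, with $\eta\in C_c^\infty(\mathfrak v)$ and $x_0\in M$. Approximating $x_0$ in $L^2(M)$ by elements of $\Aa$, we see that \eqref{Eqn:Negl} is negligible for all $x\in M_{\mathfrak v}$.

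\smallbreak

\emph{Step 2.} Let $Q$ be the fixed point algebra of $\exp\mathfrak v$, let $Q_0$ be its centre, and let $E$ be the trace preserving expectation onto $Q_0$. Moore's theorem says that a vector fixed by a noncompact closed subgroup of $G_1$ is fixed by $G_1$ \cite[Section 2.2]{Zi}. Hence $Q=M^{G_1}$ and $E\alpha_{a_s}=E$.

The automorphisms $\theta_X$ and $\Ad u$, for unitaries $u\in Q$, generate a group which preserves the family \eqref{Eqn:Negl}. By the mean ergodic theorem, $E$ is a strong limit on $L^2(M)$ of convex combinations of elements of this group. Hence $\psi(X)E(\theta_X(x)b-bx)$ is negligible.

Replacing $x$ and $b$ by their images under $\alpha_{a_s}^{-1}$ turns $\theta_X$ into $\theta_{sX}$. Letting $s\to0$, we find that $\psi(X)E(xb-bx)$ is negligible as well. We subtract the two functions and take $b\in x^*Q_0$. Put
$$c_x(X)=E\big((x-\theta_X(x))x^*\big)\in Q_0 .$$
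By Fourier expansion, $c_x\Psi$ is then negligible for all $x\in M_{\mathfrak v}$ and $\Psi\in C_c^\infty(\g,Q_0)$.

\smallbreak

\emph{Step 3.} The left action of $Q_0=L^\infty(\Sigma)$ on $L^2(M)$ commutes with $G_1$. It disintegrates $U|_{G_1}$ into representations $U^\varsigma$, $\varsigma\in\Sigma$, and
$$2\re c_x(X)(\varsigma)=\|x(\varsigma)-U^\varsigma_{\exp\ell X}\,x(\varsigma)\|^2 .$$
Let $p\in Q_0$ be the projection on which $U^\varsigma$ is trivial. Then $p(x-\alpha_g(x))=0$ for all $x\in M$ and $g\in G_1$. Applied to products, this gives $pM(x-\alpha_g(x))=0$. As $M$ is a factor and the action is faithful, $p=0$. Since $G_1$ is simple, almost every $U^\varsigma$ is faithful.

Assume now that $\ell X\neq0$ on a compact neighbourhood $K$ of $\supp\psi$. Take a sequence $x_i\in M_{\mathfrak v}$ which is dense in $L^2(M)$. By compactness of $K$, for almost every $\varsigma$ some finite sum $\sum_{i\leqslant l}\re c_{x_i}(\,\cdot\,)(\varsigma)$ has a positive lower bound on $K$. Thus there are projections $q\in Q_0$, of trace arbitrarily close to $1$, and finite sums $c=\sum c_{x_i}$, such that $qc(X)$ is invertible in $qQ_0$ for all $X\in K$. Step 2 with $\Psi=\psi\,(qc)^{-1}$ shows that $\psi q$ is negligible. Therefore so is $\psi1$, which is the desired conclusion for this $\psi$.

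\smallbreak

\emph{Step 4.} As $G_1$ and $H$ vary, the intersection of the kernels of the maps $\ell$ is an ideal containing no simple ideal. It is thus zero. A partition of unity gives the conclusion for every $\psi$ vanishing near $0$. If only $\psi(0)=0$, then Lemma \ref{Lem:Scale}, used at scale $\delta\eps$, gives $\|\psi_\eps\chi_{\delta\eps}\|_{A(G)}\leqslant C\delta$. This reduces the general case to the previous one.
\end{proof}

\begin{Prop}
\label{Prop:State}
There is a $\beta$-invariant normal state $\vartheta$ on $Z$ with $\vartheta\circ T_f=f(e)\vartheta$ for all $f\in A(G)$. Its GNS space $\Kk$, with cyclic vector $\zeta$, carries a covariant pair such that
$$\pi(f)z\zeta=T_f(z)\zeta,\qquad V_gz\zeta=\beta_g(z)\zeta,\qquad\pi(1_{\{e\}})\Kk=\C\zeta .$$
\end{Prop}

\begin{proof}
We use a theorem of Vaes \cite[Sections 3 and 4]{Va01}: an action of a locally compact quantum group is implemented on the standard form by a canonical unitary corepresentation, which does not depend on the choice of a weight. For $\widehat\alpha|_Z$, such a corepresentation is a nondegenerate representation $\pi$ of $C_0(G)$ on $L^2(Z)$. Precisely, $\widehat\alpha(z)=W(z\otimes1)W^*$ with $(\id\otimes f)(W)=\pi(f)$. The pair $(\beta_g,\Ad\lambda_g)$ is an automorphism of the coaction. Since $W$ is canonical, $\pi$ and the standard implementation of $\beta$ form a covariant pair.

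Consider the positive definite functions $f^\eps(g)=\langle\lambda_g\chi_\eps,\chi_\eps\rangle/\|\chi_\eps\|_2^2$. They have the form $(\psi^\eps)_\eps$, where $\psi^\eps$ converges in $C_c^\infty(\g)$ to some $\psi$. Apply Lemma \ref{Lem:Negl} to $\psi\circ\Ad g-\psi$. Together with Lemma \ref{Lem:Scale}, it shows that the normal states $\rho_\eps=\omega_{f^\eps}|_Z$ satisfy $\|\rho_\eps\circ\beta_g-\rho_\eps\|\to0$ for every $g$. Their vectors in the positive cone are thus almost invariant. By Lemma \ref{Lem:Borel}, the range of $\pi(1_{\{e\}})$ contains a unit vector $\zeta$.

Now $W^*(\zeta\otimes\eta)=\zeta\otimes\eta$ for all $\eta$, which gives $T_f(z)\zeta=\pi(f)z\zeta$. So the vector state $\vartheta$ of $\zeta$ satisfies $\vartheta\circ T_f=f(e)\vartheta$. By \eqref{Eqn:Scalar}, $T_{\chi_\eps}(z)\to\vartheta(z)1$ weakly. Hence $\vartheta$ is the only normal state with this invariance, and it is consequently $\beta$-invariant. The same limit shows that $\pi(1_{\{e\}})z\zeta=\vartheta(z)\zeta$. It remains to restrict $\pi$ to $\Kk=\overline{Z\zeta}$.
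\end{proof}

\section{Strict outerness}
\label{Sec:Outer}

We keep Assumption \ref{Ass:2}. The plan is to magnify a small neighbourhood of $e$, so that the dual coaction becomes an action of the vector group $\g^*$. We show that the uniformly smooth elements of the magnified algebra are scalar, first almost everywhere and then in norm. The smoothness requirement is removed at the end.

A \emph{scale} is a sequence $\eps=(\eps_k)$ of positive numbers tending to $0$. Let $Z_\Uu$ be the $C^*$-ultrapower of $Z$. Limits in $k$ are taken along $\Uu$, and ``almost all $k$'' refers to $\Uu$. Let $B_R(\eps)\subset Z_\Uu$ be the set of classes of bounded sequences $(x_k)$ with $\supp x_k\subset G(R\eps_k)$. Let $B(\eps)$ be the closure of $\bigcup_RB_R(\eps)$. This $C^*$-algebra is preserved by each $\beta_g$. For $p\in\g^*$ we put $e_p(X)=e^{ip(X)}$, and we normalise the Fourier transform by $\psi=\int\widehat\psi(p)\,e_p\,dp$.

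\begin{Lem}
\label{Lem:Sigma}
There is a continuous action $\sigma$ of $\g^*$ on the $C^*$-algebra $B(\eps)$ such that $\beta_g\sigma_p\beta_g^{-1}=\sigma_{\Ad^*(g)p}$ and
\begin{equation}
\label{Eqn:Sigma}(T_{\psi_{\eps_k}}x_k)_k=\int\widehat\psi(p)\,\sigma_p(x)\,dp\qquad(x\in B(\eps),\ \psi\in C_c^\infty(\g)).
\end{equation}
\end{Lem}

\begin{proof}
For $x\in B_R(\eps)$, let $\sigma_p(x)$ be the class of $T_{(e_{Rp}\chi)_{R\eps_k}}x_k$. This does not depend on $R$. It defines a $*$-preserving linear action with the stated covariance. By Lemma \ref{Lem:Scale}, the action is continuous in $p$, it satisfies \eqref{Eqn:Sigma}, and $\|\sigma_p(x)\|\leqslant C(1+R|p|)^m\|x\|$.

If $f(gh)=\sum_jf_j(g)f_j'(h)$ near $\supp y\times\supp y'$, with absolute convergence in $A(G)\pt A(G)$, then $T_f(yy')=\sum_jT_{f_j}(y)T_{f_j'}(y')$. This is checked on elements $xu_g$, as in Lemma \ref{Lem:Braid}. Moreover $\eps_k^{-1}\log(\exp\eps_kX\exp\eps_kY)\to X+Y$ in $C^\infty$. The two-variable form of Lemma \ref{Lem:Scale} therefore shows that $\sigma_p$ is multiplicative.

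If $x\in B_R(\eps)$ is selfadjoint, then $x^l\in B_{2lR}(\eps)$, and so $\|\sigma_p(x)\|^l\leqslant C(1+2lR|p|)^m\|x\|^l$. Letting $l\to\infty$, we see that $\sigma_p$ is contractive. It thus extends to $B(\eps)$.
\end{proof}

Let $\Ss(\eps)$ be the set of classes of sequences as above for which, in addition, $\sup_k\|x_k\|_{(l)}<\infty$ for every $l$. Let $\Cc(\eps)$ be its closure. By Lemma \ref{Lem:Braid}, $\Cc(\eps)$ is commutative, say $\Cc(\eps)=C(Y_\eps)$. By \eqref{Eqn:Smooth}, the group $\widetilde G=G\ltimes\g^*$ preserves $\Ss(\eps)$ and acts continuously on $Y_\eps$. The state $\lim_\Uu\vartheta$ defines a $\widetilde G$-invariant Radon probability measure $\nu_\eps$ on $Y_\eps$. We regard $L^2(\nu_\eps)$ as a subspace of the Hilbert space ultrapower $\Kk_\Uu$.

\begin{Prop}
\label{Prop:Dirac}
For every scale $\eps$, the measure $\nu_\eps$ is a point mass.
\end{Prop}

\begin{proof}
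\emph{Step 1: $\g^*$ acts trivially on $L^2(\nu_\eps)$.} Let $\partial^j$ be the generators of $\sigma$, so that $\partial^jx$ is the class of $i\eps_k^{-1}T_{t_j}x_k$. For $x,y\in\Ss(\eps)$, Lemma \ref{Lem:Braid} computes the class of $\eps_k^{-1}[x_k,y_k]$ in two ways. Comparing them, we obtain
\begin{equation}
\label{Eqn:Iso}
\sum_j\big(\partial_jx\;\partial^jy+\partial^jx\;\partial_jy\big)=0 .
\end{equation}
The Lie algebra $\g\oplus\g^*$ of $\widetilde G$ has the nondegenerate invariant quadratic form $(X,p)\mapsto p(X)$, by which we identify it with its dual. For $\upsilon\in Y_\eps$, consider
$$W_\upsilon=\Big\{\big((\partial^jx(\upsilon))_j,(\partial_jx(\upsilon))_j\big):x=x^*\in\Ss(\eps)\Big\}\subset\g\oplus\g^* .$$
This subspace is isotropic by \eqref{Eqn:Iso}. The map $\upsilon\mapsto W_\upsilon$ is equivariant. It is Borel, because the dimension is lower semicontinuous and the map is continuous on each set where the dimension is constant.

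By Lemma \ref{Lem:Borel}, applied to $\widetilde G$, almost every $W_\upsilon$ is an ideal. An isotropic ideal is abelian, so its projection to the semisimple algebra $\g$ is zero. Thus $\partial^jx=0$ almost everywhere, as claimed.

\smallbreak

\emph{Step 2: the ideal attached to a scale.} By Lemma \ref{Lem:Borel} and Prop.~\ref{Prop:State}, the $G$-invariant vectors of $\Kk_\Uu$ are multiples of $\zeta$. So $G$ acts ergodically on $(Y_\eps,\nu_\eps)$. Hence there is an ideal $\n(\eps)$ of $\g$ such that $W_\upsilon=\n(\eps)^\perp\subset\g^*$ almost everywhere. The subgroup of $G$ with Lie algebra $\n(\eps)$ acts trivially on $L^2(\nu_\eps)$.

\smallbreak

\emph{Step 3: choice of three scales.} Suppose that $\nu_\eps$ is not a point mass. Then there is $x\in\Ss(\eps)$ with $\vartheta(x_k)=0$ and $\|x_k\zeta\|=1$ for almost all $k$. Let $\mu_k$ be the distribution of $|t|$ under the spectral measure of $x_k\zeta$ for $\pi$. It is a probability measure on $(0,R\eps_k]$.

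Let $s$ be any scale and let $\psi$ vanish near $0$. Step 1 and \eqref{Eqn:Sigma}, applied to the element $(T_{\psi_{s_k}}x_k)$ of $\Ss(s)$, give $\pi(\psi_{s_k}^2)x_k\zeta\to0$. Therefore
$$\lim\mu_k([s_k/a,\,as_k])=0\qquad\text{for every }a>1 .$$
For $0<\theta<1$, let $s_k(\theta)$ be the least integer power of $2$ with $\mu_k((0,s_k(\theta)])\geqslant\theta$. It follows that $\mu_k((0,as_k(\theta)])\to\theta$ for every $a>0$.

Since $\g$ has finitely many ideals, we can choose $\theta<\theta'<\theta''$ such that the corresponding scales $s,s',s''$ satisfy $\n(s)=\n(s'')=:\n$. We have $s_k/s_k'\to0$. Put
$$v_k=T_{\chi_{s_k''}-\chi_{s_k'}}(x_k).$$
Then $v\in\Ss(s'')$ and $\|v\zeta\|^2=\theta''-\theta'>0$.

\smallbreak

\emph{Step 4: interaction between the scales.} Fix $j$ with $X_j\notin\n$. Define $\eta_i\in\Kk_\Uu$ as the class of $\pi(t_it_j/|t|^2)v_k\zeta$, so that $\|\eta_i\|\leqslant1$. We claim that
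\begin{equation}
\label{Eqn:Cross}
\sum_i\partial_i(y)\,\eta_i=0\qquad(y\in\Ss(s)).
\end{equation}
Let $\psi(X)=(\chi(X/2)-\chi(X))\langle X,X_j\rangle/|X|^2$. For the powers $r$ of $2$ in $[s_k',s_k'')$, put $z_{k,r}=r^{-1}T_{\psi_r}x_k$, and let $z_k=\sum_rz_{k,r}$. Then $\eta_i$ is the class of $T_{t_i}(z_k)\zeta$. By \eqref{Eqn:Smooth}, $\|z_{k,r}\|_{(m+2)}\leqslant C/r$. The two estimates of Lemma \ref{Lem:Braid} give
$$\|[y_k,z_k]\|\leqslant C\,\frac{s_k}{s_k'},\qquad\Big\|[z_{k,r},y_k]-\sum_i\partial_i(y_k)T_{t_i}(z_{k,r})\Big\|\leqslant Cr .$$
Since $\sum_rr\leqslant s_k''$, this proves \eqref{Eqn:Cross}.

For almost every $\upsilon\in Y_s$, Step 2 provides $y\in\Ss(s)$ with $\partial_iy(\upsilon)=\delta_{ij}$ for all $i$. Let $\delta>0$. Using a partition of unity on a compact set of measure at least $1-\delta$, we find finitely many $b_l\in C(Y_s)_+$ and $y_l\in\Ss(s)$ such that $b=\sum b_l$ satisfies
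$$b\leqslant1,\qquad\int b\,d\nu_s\geqslant1-\delta,\qquad\Big\|\sum_lb_l\,\partial_iy_l-\delta_{ij}b\Big\|\leqslant\delta .$$
By \eqref{Eqn:Cross}, $\|b\eta_j\|\leqslant n\delta$. Both $b$ and $v$ lie in the commutative algebra $\Cc(s'')$, so $\|(1-b)v\zeta\|\leqslant\|v\|\sqrt\delta$. Letting $\delta\to0$, we get $\langle\eta_j,v\zeta\rangle=0$.

Push the spectral measures of $v_k\zeta$ to the projective space $P(\g)$ by $g\mapsto[\log g]$, and take the limit. The result is a nonzero measure. Since $\langle\eta_j,v\zeta\rangle=0$ whenever $X_j\notin\n$, it is carried by $P(\n)$. Since $\n=\n(s'')$, the subgroup with Lie algebra $\n$ fixes $v\zeta$, and so it preserves this measure. But it fixes no line in $\n$. This contradicts Lemma \ref{Lem:Borel}.
\end{proof}

\begin{Prop}
\label{Prop:Trivial}
For every scale $\eps$, we have $\Cc(\eps)=\C1$.
\end{Prop}

\begin{Rem}
Prop.~\ref{Prop:Dirac} says nothing about null sets of $Y_\eps$. The proof below thickens such a set repeatedly, halving the scale each time. The set must then remain negligible, although it eventually fills the whole space.
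\end{Rem}

\begin{proof}
Choose $\psi\in C_c^\infty(\g)$ with $\psi(0)=1$ and $\widehat\psi\geqslant0$. By analyticity, $\widehat\psi>0$ almost everywhere. Choose probability densities $w_0\in C_c^\infty(G)$ and $w_1>0$, and put $P_r=T_{\psi_r}\beta_{w_0}\beta_{w_1}$. This map preserves selfadjointness. It takes values in the elements supported in $G(Cr)$, and $\|P_ry\|_{(l)}\leqslant C_l\|y\|$.

Let $s$ be any scale. By \eqref{Eqn:Sigma}, the sequences of maps $(P_{s_k})$ and $(P_{s_k/2})$ act on $\Cc(s)$ as averages $y\mapsto\kappa*y$ and $y\mapsto\kappa'*y$ over $\widetilde G$. The probability measures $\kappa$ and $\kappa'$ are equivalent to Haar measure and do not depend on $s$.

Fix a compact set $K\subset\widetilde G$ with $\kappa'(K)\geqslant0.9$. The functions $u\in L^\infty(\widetilde G)$ with $0\leqslant u\leqslant1$ and $\int u\,d\kappa\geqslant1/3$ form a weak$^*$ compact set. On its product with $K$, the function $(u,\gamma')\mapsto\int u(\gamma'\gamma)\,d\kappa(\gamma)$ is continuous and strictly positive. It is thus at least $2\delta$ for some $0<\delta\leqslant1/4$. Let $\phi_0,\phi_1,\phi_2\colon\R\to[0,1]$ be smooth nondecreasing functions which pass from $0$ to $1$ on $[\delta,2\delta]$, $[1/3,1/2]$ and $[1/2,2/3]$, respectively. Evaluating at the points of $Y_s$, we see that for $0\leqslant y\leqslant1$ in $\Cc(s)$,
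\begin{equation}
\label{Eqn:Spread}
\kappa'*\phi_0(\kappa*y)\geqslant0.9\,\phi_1(\kappa*y).
\end{equation}

By Prop.~\ref{Prop:Dirac}, $\nu_\eps$ is the point mass at a $\widetilde G$-fixed point $\upsilon_0$. Suppose that $Y_\eps$ contains another point $\upsilon_1$. Choose $y_0\in C(Y_\eps)$ with $0\leqslant y_0\leqslant1$ and $y_0(\upsilon_0)=0$, equal to $1$ on a compact piece of the orbit of $\upsilon_1$. We take this piece so large that $(\kappa*y_0)(\upsilon_1)\geqslant0.9$. Lift $y_0$ to positive contractions $y_{0,k}\in Z$, and define recursively
$$\eps_{j,k}=2^{-j}\eps_k,\qquad h_{j,k}=P_{\eps_{j,k}}(y_{j,k}),\qquad y_{j+1,k}=\phi_0(h_{j,k}).$$
We claim that for almost all $k$, and simultaneously for all $j\geqslant0$,
\begin{equation}
\label{Eqn:AllJ}
\vartheta(y_{j,k})\leqslant\delta,\qquad h_{j+1,k}\geqslant0.9\,\phi_1(h_{j,k})-0.1 .
\end{equation}
Indeed, let $(j_k)$ be any sequence of indices and let $s_k=\eps_{j_k,k}$. Then $(y_{j_k,k})$ defines a positive contraction $y\in\Cc(s)$. If the second inequality failed at $j_k$ for almost all $k$, this would contradict \eqref{Eqn:Spread}. The first inequality holds at $j=0$ for almost all $k$. Suppose that, for almost all $k$, it fails for the first time at $j_k+1$. At the fixed point carrying $\nu_s$ we then have $\kappa*y=y\leqslant\delta$, so $\phi_0(\kappa*y)$ vanishes there. Thus $\vartheta(y_{j_k+1,k})\to0$, a contradiction.

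Put $e_{j,k}=\phi_2(h_{j,k})$. By the choice of $y_0$, $\|e_{0,k}\|=1$ for almost all $k$. Fix a large $k$ for which this and \eqref{Eqn:AllJ} hold, and write $h_j$, $y_j$, $e_j$ and $r_j=\eps_{j,k}$. The constants below do not depend on $j$ or $k$.

By Lemma \ref{Lem:Braid}, $\|[h_j,h_{j+1}]\|\leqslant Cr_j$. The same bound follows for the commutators of the smooth functions $\phi_i$ of these elements. Hence $d=(1-e_{j+1})e_j$ satisfies $\|\phi_1(h_j)d-d\|\leqslant Cr_j$. By \eqref{Eqn:AllJ},
$$\tfrac23\,d^*d\;\geqslant\;d^*h_{j+1}d\;\geqslant\;0.8\,d^*d-Cr_j .$$
So $\|(1-e_{j+1})e_j\|\leqslant C\sqrt{r_j}$. Summing the geometric series, we see that all products $e_j\cdots e_1e_0$ lie within $C\sqrt{\eps_k}$ of $e_0$. Consequently
$$\|e_je_0-e_0\|\leqslant C\sqrt{\eps_k}\qquad\text{for all }j .$$
The $e_j$ are approximated, uniformly in $j$, by polynomials in $h_j$. By \eqref{Eqn:Scalar}, a weak cluster point of $(e_j)$ is therefore a scalar $c$, and $|c-1|\leqslant C\sqrt{\eps_k}$. On the other hand $e_j\leqslant y_{j+1}$, so $c\leqslant\delta\leqslant1/4$ by \eqref{Eqn:AllJ}. For large $k$ this is absurd.
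\end{proof}

\begin{Th}
\label{Thm:Outer}
Under Assumption \ref{Ass:2}, $Z=\C1$.
\end{Th}

\begin{proof}
Suppose that $Z\neq\C1$. We first show that for every open neighbourhood $O$ of $e$, some nonzero element of $Z$ has compact support in $O\setminus\{e\}$. If not, all elements supported in $O$ are scalar. Pick $g\neq e$ in the support of an element of $Z$. As the centre of $G$ is trivial, there is $h$ with $g^{-1}hgh^{-1}\in O\setminus\{e\}$. Let $z\neq0$ be supported in a sufficiently small neighbourhood of $g$. Then $z^*z$ and $zz^*$ are scalar, so $z$ is invertible. Hence $z^*\beta_h(z)$ is nonzero and is supported in $O\setminus\{e\}$, a contradiction.

\smallbreak

Fix a probability density $w\in C_c^\infty(\g)$, and let $w^r$ be its image under $X\mapsto\exp rX$. For small $\eps,r>0$, consider the norm
$$\Theta(\eps,r)=\big\|T_{\chi_\eps}\beta_{w^r}-\vartheta(\cdot)1\big\|_{Z\to Z},$$
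which is continuous in $r$. For fixed $r$, the maps $T_{\chi_{\eps_k}}\beta_{w^r}$ preserve $\vartheta$ and send bounded sequences into $\Ss((\eps_k))$. By Prop.~\ref{Prop:Trivial}, $\Theta(\eps,r)\to0$ as $\eps\to0$. For fixed $\eps$, the first paragraph gives $z\neq0$ with $T_{\chi_\eps}z=z$ and $\vartheta(z)=0$. So $\liminf_{r\to0}\Theta(\eps,r)\geqslant1$. We can therefore find scales $\eps$ and $r$ with
$$\Theta(\eps_k,r_k)=1/2\qquad\text{for all }k .$$

Let $B\subset B(\eps)$ be the closure of the classes of bounded sequences such that, for some $R$, $\supp x_k\subset G(R\eps_k)$ and $\|\beta_{\exp X}(x_k)-x_k\|\leqslant R|X|/r_k$ for all $X$. This $C^*$-algebra is preserved by $\beta$ and, by Lemma \ref{Lem:Scale}, by $\sigma$. The automorphisms $(\beta_{\exp r_kX})_k$ define a continuous action of the \emph{vector group} $\g$ on $B$, since the Campbell--Hausdorff corrections are $O(r_k^2)$. This action commutes with $\sigma$, since $\Ad(\exp r_kX)\to1$. Thus $\g\oplus\g^*$ acts on $B$, and $\beta$ normalises this action through $\Ad\oplus\Ad^*$.

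The maps $T_{\chi_{\eps_k}}\beta_{w^{r_k}}$ send $Z_\Uu$ into $B$, so $B\neq\C1$. On $B$ they act as the average against a Schwartz function of integral $1$ on $\g\oplus\g^*$. This average has norm at most $1/2$ on the invariant subspace $B_0=B\cap\ker(\lim_\Uu\vartheta)$. Hence the Arveson spectrum $\Lambda$ of $B_0$ is nonempty and misses an open neighbourhood $O$ of $0$. In particular, elements of $B$ with spectrum in $O$ are scalar.

We repeat the argument of the first paragraph. Let $\lambda\in\Lambda$. The connected group $G$ does not fix $\lambda$, so $g\lambda-\lambda\in O\setminus\{0\}$ for some $g$. Let $x\in B$ be nonzero, with spectrum in a sufficiently small neighbourhood of $\lambda$. Then $x^*x$ and $xx^*$ are scalar, so $x$ is invertible. Hence $x^*\beta_g(x)$ is nonzero and has spectrum in $O\setminus\{0\}$. This is a contradiction.
\end{proof}

\section{Ergodic actions of semisimple groups}
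\label{Sec:Main}

\begin{Prop}
\label{Prop:NoFactor}
A connected semisimple Lie group with finite centre and no compact factors has no action on a $\mathrm{II}_1$ factor for which $L$ has compact resolvent.
\end{Prop}

\begin{proof}
Suppose that such an action of $G$ on $M$ exists. The fixed point algebra of the centre of $G$ is a finite direct sum of $G$-invariant $\mathrm{II}_1$ factors. We pass to one summand and divide $G$ by the kernel of the action. Then Assumption \ref{Ass:2} holds and the resolvent is still compact. The group is nontrivial, since $\Hh_0$ is infinite-dimensional.

Let $M$ act on $L^2(G,\Hh_0)$ by $(\iota(x)\xi)(g)=\alpha_g^{-1}(x)\xi(g)$. Then $M\rtimes G$ is the fixed point algebra of $M\vn B(L^2(G))$ under $\alpha\otimes\Ad\rho$, where $\rho$ is the right regular representation \cite[Ch.~X]{Ta}. The commutant of $\iota(M)\cup(M'\otimes1)$ is
$$Q=\iota(M)'\cap\big(M\vn B(L^2(G))\big).$$
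It is invariant under this action, it contains $L^\infty(G)$ equivariantly, and its fixed point algebra is $Z$. By Landstad duality, a von Neumann algebra with a $G$-action and an equivariant copy of $L^\infty(G)$ is generated by this copy and the fixed points \cite[Ch.~II, \S2]{NT}. Theorem \ref{Thm:Outer} thus gives $Q=L^\infty(G)$. As $Q$ is abelian and diffuse, the representation of $M\odot M'$ on $L^2(G,\Hh_0)$ has no nonzero factorial subrepresentation.

However, the vector $f_1^{1/2}\Omega$ defines the functional $\rho_{\check f_1}$. By \eqref{Eqn:Coarse}, it generates a subrepresentation which embeds in $\Hh_0\otimes\Hh_0$. That representation is factorial, a contradiction.
\end{proof}

\begin{Th}
\label{Thm:Main}
Let $G$ be a connected semisimple Lie group with finite centre and no compact factors. Let it act faithfully and ergodically on a von Neumann algebra $M$, preserving a faithful normal state. The following are equivalent:
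\begin{enumerate}
\item $D$ has compact resolvent;
\item there are a cocompact lattice $\Gamma\subset G$ and an irreducible projective representation $\Gamma\to PU(k)$ such that $M$ is equivariantly isomorphic to the induced algebra $L^\infty(G,M_k(\C))^\Gamma$.
\end{enumerate}
In this case $\Aa$ is the algebra of smooth sections of the flat bundle $G\times_\Gamma M_k(\C)$, and the summability exponent $n$ is optimal.
\end{Th}

\begin{proof}
Under 2, $D$ is a first order elliptic operator on the closed manifold $G/\Gamma$. This gives 1 and the last sentence.

Assume 1. By Theorem \ref{Thm:Sum}, $\varphi$ is a trace. Let $C(Y)$ be the algebra of norm-continuous elements of the centre of $M$, and let $\nu$ be the measure defined by $\varphi$. The centre is then $L^\infty(Y,\nu)$. For each $\upsilon\in Y$, Prop.~\ref{Prop:Dom} shows that the image of $f_1$ under $g\mapsto g^{-1}\upsilon$ is at most $C\nu$. So every orbit has positive measure, and by ergodicity full measure. Hence $Y=G/H$ for a closed cocompact subgroup $H$.

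By Takesaki's imprimitivity theorem \cite[Ch.~X, \S4]{Ta}, $M$ is induced from an action of $H$ on a finite factor $M_0$. Apply the first part of Lemma \ref{Lem:Borel} to the image of $\nu$ under $gH\mapsto\Ad(g)\operatorname{Lie}(H)$. It shows that the identity component $G_0$ of $H$ is normal in $G$. Let $G_1$ be the complementary connected normal subgroup.

A small open set $O\subset G_1$ is a chart of $G/H$. The vectors of $\Hh_0$ supported in it form the space $L^2(O)\otimes L^2(M_0)$. There $G_0$ acts on the second factor, and the Lie algebra of $G_1$ acts on the first. For a fixed unit vector $\eta\in C_c^\infty(O)$ and smooth $\xi$, we thus have
$$\langle L(\eta\otimes\xi),\eta\otimes\xi\rangle\leqslant C\,\langle(1+L_0)\xi,\xi\rangle,$$
where $L_0$ is the Laplacian of $G_0$ on $L^2(M_0)$. Hence $L_0$ has compact resolvent.

It follows that $M_0$ is a matrix algebra $M_k(\C)$. This is clear if $G_0$ is trivial, and otherwise it is Prop.~\ref{Prop:NoFactor}. Every continuous homomorphism $G_0\to PU(k)$ is trivial, so the normal subgroup $G_0$ acts trivially on $M$. By faithfulness, $\Gamma=H$ is discrete. Finally, ergodicity means that $M_k(\C)^\Gamma=\C1$.
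\end{proof}

\section{Remarks, examples and counterexamples}
\label{Sec:Ex}

Three comments delimit our results.
\begin{itemize}
\item For a general group, $n$ is only an upper bound for the degree of summability, since a normal subgroup may act trivially.
\item Theorem \ref{Thm:Sum} is also a statement of ergodic theory. No connected amenable Lie group acts with an invariant faithful normal state and a spectral gap on a type III factor, or on a noninjective algebra.
\item We do not classify the actions of groups with compact factors or with a nontrivial radical. Nor do we treat the questions of \cite{GG} on the Hochschild class and Poincar\'e duality for such groups.
\end{itemize}

\begin{Ex}
On a quantum Heisenberg manifold, the centre of the Heisenberg group acts through a circle. Its fixed point algebra is $C(\T^2)$, on which the group acts by all translations. Averaging over these two compact groups in turn, we see that almost invariant vectors are close to $\C\Omega$. Theorem \ref{Thm:Sum} therefore gives a $3^+$-summable spectral triple. This recovers the summability proved in \cite{CS}, which was out of reach of \cite{GG}, without computing any eigenvalue.
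\end{Ex}

\begin{Ex}
Both hypotheses in point 2 of Theorem \ref{Thm:Intro} are needed. An irrational linear flow on $\T^2$ is ergodic but has no spectral gap, and the spectrum of $D$ is $\R$. If $G$ is not amenable, the Gaussian action of its regular representation has a spectral gap. But $\Hh_0$ contains $L^2(G)$, so the resolvent is not compact.
\end{Ex}

\begin{Ex}
For $G=\mathrm{PSL}_2(\R)$, Theorem \ref{Thm:Main} says that the only examples are flat matrix bundles over the unit tangent bundles of closed orientable hyperbolic $2$-orbifolds. This contrasts with $\T^2$, which acts ergodically on the hyperfinite $\mathrm{II}_1$ factor $R$.
\end{Ex}

\begin{Ex}
Theorem \ref{Thm:Intro2} fails without semisimplicity, as the ergodic actions of $\T^2$ on $R$ show. It fails for compact groups, because $SO(3)$ acts faithfully by inner automorphisms on $M_2(\C)\otimes R$. It also fails for infinite factors, because of the inner action on $B(L^2(G))$.
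\end{Ex}

We end with a noncommutative form of the theorem of Stuck and Zimmer \cite{SZ}. That theorem concerns connected simple Lie groups with trivial centre and real rank at least two. It states that a nontrivial ergodic probability measure preserving action of such a group is either essentially free or isomorphic to $G/\Gamma$ for a lattice $\Gamma$.

\begin{Cor}
Let such a group $G$ act nontrivially on a von Neumann algebra $M$, preserving a faithful normal tracial state. Suppose that the action on the centre $\mathcal Z(M)$ is ergodic. Then either $M'\cap(M\rtimes G)=\mathcal Z(M)$, or the action is induced from a lattice.
\end{Cor}

\begin{proof}
If $M$ is a factor, it is of type $\mathrm{II}_1$ and Theorem \ref{Thm:Outer} applies. Otherwise we apply \cite{SZ} to $\mathcal Z(M)=L^\infty(Y)$. If $Y=G/\Gamma$, the action is induced from $\Gamma$. If the action on $Y$ is essentially free, the map $(g,\upsilon)\mapsto(g\upsilon,\upsilon)$ is injective off a null set. In the notation of Prop.~\ref{Prop:NoFactor}, the algebras $\iota(\mathcal Z(M))$ and $\mathcal Z(M)\otimes1$ then generate $L^\infty(G\times Y)$. So every element of $M'\cap(M\rtimes G)$ commutes with $L^\infty(G)$. It is therefore supported in $\{e\}$, and it belongs to $\mathcal Z(M)$.
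\end{proof}

\end{document}
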